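\documentclass[10pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ed}{\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\uL}{\underline{L}}
\newcommand{\cg}{\mathring{\gamma}}
\newcommand{\tg}{\tilde{\gamma}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
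\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}

\title{\textsc{Naked Singularities from Smooth Asymptotically Flat Vacuum Initial Data in Higher Dimensions}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study weak cosmic censorship for smooth solutions of the Einstein vacuum equations. In every spacetime dimension $d+1\geq 5$, we construct smooth, complete, asymptotically flat vacuum initial data with one end whose maximal development contains a naked singularity. The curvature blows up in finite proper time along a geodesic which is visible from infinity, and future null infinity is incomplete. For $d\geq 6$ the data are posed on $\R^d$. The singularity is modelled on an explicit analytic self-similar solution, which we join to infinity along a null hypersurface. Thus, in these dimensions, smoothness of the data cannot replace the genericity hypothesis in the censorship conjecture.
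\end{abstract}

\tableofcontents

\section{Introduction}\label{sec 1}

This paper is concerned with whether a vacuum spacetime evolving from smooth initial data can form a singularity that is seen from null infinity.

The weak cosmic censorship conjecture of Penrose \cite{P1969} asserts that singularities are hidden in black holes. The Penrose inequality was devised in \cite{P1973} as a test of it. Sauter \cite{S2008} and Le \cite{L2022} \cite{L2024} approached the null version of the test by following a foliation of a null hypersurface from a nearly Schwarzschild horizon to infinity. Recent preprints prove the inequality for general initial data \cite{O2026a}, for a class of hyperboloidal data \cite{O2026b}, and for Penrose's null shells \cite{WW2026}. So the test has produced no naked singularity, and one has to look for such singularities directly.

Christodoulou \cite{C1994} found naked singularities for a spherically symmetric scalar field and proved their instability \cite{C1999a}. Accordingly the conjecture is now stated as the completeness of future null infinity for generic asymptotically flat data \cite{C1999b}. Vacuum examples in $3+1$ dimensions were constructed by Rodnianski and Shlapentokh-Rothman \cite{RS2023} \cite{S2022}. In all these examples the data have only limited H\"older regularity across the past light cone of the singularity. Smooth examples exist with matter, for instance for a perfect fluid \cite{GHJ2023}.

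In higher dimensional vacuum gravity there is numerical evidence for naked singularities, from critical collapse \cite{BCS2005} and from unstable black strings and rings \cite{LP2010} \cite{FKT2016}. The work closest to ours is that of An and Zhang \cite{AZ2018}. By a partly numerical argument they obtained self-similar vacuum naked singularities on $\R^{3+1}\times\Sp^2$, whose end is not asymptotically Euclidean. To our knowledge, no naked singularity has been proved to form from smooth asymptotically flat vacuum data, in any dimension. The following is a summary of our main result.

\begin{theorem}[Sketch of theorem \ref{thm main}]
For every $d\geq4$ there are $C^\infty$, complete, one-ended, asymptotically flat vacuum initial data of dimension $d$ whose maximal globally hyperbolic development has incomplete future null infinity. The Kretschmann scalar blows up in finite proper time along a timelike geodesic, every point of which is visible from infinity. The initial manifold is simply connected, and it is $\R^d$ when $d\geq6$.
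\end{theorem}

The singularity itself is given by an explicit solution.

\begin{theorem}[Sketch of theorem \ref{thm model}]
In spacetime dimensions $5$ and $7$ there is a self-similar vacuum solution in which a $2$-sphere shrinks to a singular point, and which is analytic across both the past and the future light cone of that point.
\end{theorem}

We indicate the origin of the ingredients. Self-similar vacuum metrics built from cones over Poincar\'e--Einstein metrics are the ambient metrics of Fefferman and Graham \cite{FG2012}; see \cite{A2005} \cite{RS2018} for their Lorentzian geometry. They are in general not smooth at the light cones. We locate exceptional smooth ones within the known families of Einstein metrics of \cite{PP1987} \cite{WW1998}.

The passage to an asymptotically flat spacetime uses a variant of the handle attachment of Lawson and Michelsohn \cite{LM1984}, and then a characteristic gluing. In the latter, a pulse of shear with uniform energy followed by a boost goes back to \cite{C2009} \cite{LY2015} \cite{KU2023}. Damping along a horizon is also used by Czimek \cite{Cz2026}. The far region is treated with the solution operators of \cite{MT2022} and the energy method of \cite{LR2010} \cite{CCL2006}.

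Our result does not cover $3+1$ dimensions. We also make no claim that the singularity is stable, so the conjecture for generic data is not contradicted.

\section{Null hypersurfaces and null infinity}\label{sec 2}

This section fixes the notation, recalls the facts we need on characteristic data, and defines a naked singularity. Throughout, spacetimes have dimension $d+1$ with $d\geq4$, and $n=d-1$. Smooth means $C^\infty$, and convergence means $C^\infty$ convergence on compact sets.

\subsection{Connection coefficients and state of a section}

Let $\cH=I\times S$ be an outgoing null hypersurface with closed sections, and let $v\in I$ be an affine parameter increasing to the future. In Gaussian null coordinates near $\cH=\{s=0\}$,
\begin{equation}\label{eqn normal}
g=2\,\ed v\,\ed s+F\,\ed v^2+\gamma_{ij}(\ed\theta^i+b^i\ed v)(\ed\theta^j+b^j\ed v),
\qquad b=F=\partial_sF=0\ \text{ on }\cH .
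\end{equation}
The future side of $\cH$, which is its inside, is $\{s<0\}$. The level sets of $v$ are incoming null hypersurfaces. For small $\kappa>0$, the function $\kappa v-s$ has timelike gradient where $|s|=O(\kappa)$, on any compact range of $v$.

The vectors $L=\partial_v$ and $\uL=2\partial_s$ form a conjugate null frame along $\cH$, as in \cite{L2022}. The second fundamental form is $\chi=\frac12\partial_v\gamma$ and the torsion is $\eta(X)=\frac12g(\nabla_X\uL,L)$. Put $\gamma_j=\partial_s^j\gamma|_{s=0}$.

\begin{definition}
The state of a section $\{v=\mathrm{const}\}$ is the list $(\gamma,\tr\chi,\eta,\gamma_1,\gamma_2,\dots)$, with the product topology. A formal vacuum solution along $\cH$ is a Taylor series in $s$ of the form \eqref{eqn normal} whose Ricci tensor vanishes to all orders.
\end{definition}

The second notion does not depend on the choice of affine parameter. If $L$ is replaced by $L/\beta$ for a constant $\beta>0$, the state changes by the boost
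\begin{equation}\label{eqn boost}
(\gamma,\tr\chi,\eta,\gamma_j)\mapsto(\gamma,\beta^{-1}\tr\chi,\eta,\beta^j\gamma_j).
\end{equation}

\subsection{Basic equations along a null hypersurface}\label{subsec basic}

On $\cH$ write $\gamma=\Phi^2\tg$, where the volume form of $\tg$ is independent of $v$. Then $\tr\chi=n\,\partial_v\Phi/\Phi$, and the vacuum equations give
\begin{align}
&\partial_v^2\Phi=-\frac1{4n}|\partial_v\tg|^2_{\tg}\,\Phi, \label{eqn ray}\\
&\partial_v\eta+\tr\chi\,\eta=\dv\chi-\ed\tr\chi . \label{eqn eta}
\end{align}
We use the following known facts, which hold in every dimension.
\begin{enumerate}[label=\ref{subsec basic}.\alph*.,leftmargin=.45in]
\item (\cite{R1990} \cite{CC2023}.) A formal vacuum solution is determined by $\tg$ on $\cH$ and the state of one section, and depends continuously on them. It can be continued along $\cH$ with any smooth continuation of $\tg$, as long as the solution of \eqref{eqn ray} stays positive. Indeed, after \eqref{eqn ray} and \eqref{eqn eta}, the other Taylor coefficients are found one at a time from linear transport equations and algebraic equations.
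\item (\cite{R1990} \cite{CP2012} near the intersection; \cite{Lu2012} for $d=3$ and \cite{CTG2023} for all $d$ along the hypersurfaces.) Take two null hypersurfaces issuing to the future from a closed spacelike surface of codimension two. Prescribe smoothly the conformal class of $\gamma$ on both, and the metric, the two expansions and the torsion on the surface. Then there is a smooth vacuum development on a future neighbourhood of any compact initial parts of the hypersurfaces on which $\Phi>0$. It is unique, and each point depends only on the data in its past. The same holds with time reversed.
\end{enumerate}

We need the width of the neighbourhood to be uniform in a family. This follows from Rendall's reduction to a Cauchy problem.

\begin{lemma}\label{lem real}
Let $\fg_\eps\to\fg_0$ be formal vacuum solutions along $[-2c,v_1+2]\times S$. Suppose that for $|v|\leq2c$ they are the Taylor series of vacuum metrics $g'_\eps\to g'_0$ of the form \eqref{eqn normal}, defined on a fixed neighbourhood. Then there is a region
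\[
\cV=\{-c\leq v\leq v_1,\ -s_0\leq s\leq0\},\qquad s_0>0,
\]
and for each small $\eps\geq0$ a smooth vacuum metric $g_\eps$ on a neighbourhood of $\cV$ with Taylor series $\fg_\eps$, such that $g_\eps=g'_\eps$ on $\cV\cap\{v\leq c\}$ and $g_\eps\to g_0$ on $\cV$.
\end{lemma}

\begin{proof}
On $\{v=v_1+2,\ s\geq0\}$ choose a conformal class with the required Taylor series, by Borel's lemma, and solve to the past. This gives $g_\eps$ on the side $s\geq0$, where no uniformity is claimed. For $\eps=0$ solve also to the future from the hypersurface $\{v=-2c\}$ of $g'_0$. By \ref{subsec basic}.a both sides have the series $\fg_0$, so they form a smooth vacuum metric $g_0$.

By Borel's lemma again, choose metrics $\hat g_\eps\to g_0$ of the form \eqref{eqn normal} with series $\fg_\eps$, equal to $g'_\eps$ on $\{s\leq0,\ v\leq c\}$. The tensor $\mathbf 1_{\{s>0\}}\Ric(\hat g_\eps)$ is smooth and tends to zero. Take it as the source of the reduced Einstein equations in wave map gauge relative to $\hat g_\eps$. Pose the Cauchy data of $\hat g_\eps$ on $\{s=\kappa v\}$, with $\kappa$ small and fixed. By Cauchy stability the solution exists on a fixed neighbourhood of $[0,v_1]\times S$ and converges to $g_0$.

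By uniqueness the solution equals $\hat g_\eps$ outside the future set $\{s\leq0,\ v\geq c\}$. The gauge vector therefore vanishes outside this set. Inside it the gauge vector solves a homogeneous wave equation, so it vanishes everywhere. Hence the solution is vacuum for $s\leq0$, and we take it as $g_\eps$ on that side.
\end{proof}

\subsection{Asymptotic flatness and naked singularity}

Vacuum initial data $(\Sigma,\bar g,k)$ are \emph{asymptotically flat of order $p>\frac{d-2}2$ with one end} if $\Sigma$ has no boundary, the complement of a compact set is the exterior of a ball in $\R^d$, and there
\[
\partial^j(\bar g-e)=O(r^{-p-j}),\qquad \partial^jk=O(r^{-p-1-j}),\qquad j\geq0 .
\]
Here $e$ is the Euclidean metric. Such data are complete.

Let $(M,g)$ be the maximal future globally hyperbolic development \cite{CG1969}. We say that an outgoing null hypersurface in $M$ with spherical sections \emph{reaches null infinity} if its generators are future complete and it eventually lies in a chart $(\bt,\bx)$ in which, along it, $|\bx|\to\infty$, $\bt-|\bx|$ is bounded, and $g$ tends to the Minkowski metric. A point is \emph{visible} if it lies in the causal past, in $M$, of such a hypersurface. The next definition follows \cite{C1999b} \cite{RS2023}.

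\begin{definition}[Incomplete null infinity]\label{def incomplete}
Let $\cH\subset M$ reach null infinity, with affine parameter $v$. Let $N$ be the future directed null normal of its sections with $g(N,\partial_v)=-1$. Future null infinity is incomplete if there are points of $\cH$ with $v\to\infty$ such that the maximal geodesics of $M$ issuing from them with velocity $N$ have uniformly bounded affine length. In this case $M$ is said to contain a naked singularity.
\end{definition}

\section{Self-similar background spacetime}\label{sec 3}

In this section we construct the local model of the singularity.

\subsection{Two Einstein metrics}

Let $\ell\in\{1,2\}$ and $\frac1{2\ell+1}<\nu<1$. Put $\nu_1=\nu$ and $\nu_2=1$, let $i$ run from $1$ to $\ell$, and define
\[
\alpha=\frac{(2\ell+1)\nu-1}{1+(2\ell-1)\nu}\in(0,1),\qquad
A_i=\frac1{(2\ell+1)\nu_i+\alpha},\qquad
V(\rho)=\frac{(\rho^2-1)(\rho^2-\alpha\nu)}{\rho^2-\nu}.
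\]
Let $g_i$ be unit round metrics on $\ell$ copies of $\Sp^2$, with area forms $\omega_i$. Let $\sigma$ be a multiple of a connection form on a circle bundle over their product, with $\ed\sigma=\sum_i2A_i\sqrt{\nu_i}\,\omega_i$. For $\rho>1$ consider
\begin{equation}\label{eqn h}
h=\frac{\ed\rho^2}{V}+V\sigma^2+\sum_iA_i(\rho^2-\nu_i)\,g_i .
\end{equation}
It satisfies
\begin{equation}\label{eqn einstein}
\Ric(h)=-(2\ell+1)h,
\end{equation}
as we verify in appendix \ref{appen A}. For $\ell=1$ it is the Taub--bolt--anti-de Sitter metric with zero mass parameter. Two features will matter: $V$ is even in $\rho$, and $\alpha>0$.

\begin{lemma}\label{lem bolt}
For a suitable $\nu$, the metric $h$ extends analytically over $\rho=1$ to the total space $X$ of a vector bundle of rank $2\ell$ over $\Sp^2$. For $\ell=1$ the bundle has Euler number $\pm3$. For $\ell=2$ it is trivial.
\end{lemma}

\begin{proof}
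Put $\xi=\int_1^\rho V^{-1/2}\ed\rho$. Then $\rho$ is an even analytic function of $\xi$, with
\[
\rho-1=\tfrac14V'(1)\xi^2+O(\xi^4),\qquad V'(1)=2\,\frac{1+(2\ell+1)\nu}{1+(2\ell-1)\nu}.
\]
All coefficients of $h$ are even in $\xi$. So it suffices that the collapsing fibre be Euclidean to leading order. Use polar angles $(\vartheta_i,\phi_i)$ on the spheres, with suitable orientations.

For $\ell=1$ take $\sigma=2A_1\sqrt\nu\,(\ed\psi+\cos\vartheta_1\ed\phi_1)$, with $\psi$ of period $4\pi/3$. There is no cone angle if $2A_1\sqrt\nu\,V'(1)=3$, that is,
\[
\frac{4\sqrt\nu\,(1+3\nu)}{3\nu^2+6\nu-1}=3 .
\]
The left side is $2\sqrt3>3$ at $\nu=\frac13$ and $2$ at $\nu=1$, so there is a solution.

For $\ell=2$ take $\sigma=2A_2(\ed\psi+\cos\vartheta_2\ed\phi_2+2\cos\vartheta_1\ed\phi_1)$, with $\psi$ of period $4\pi$. This requires $A_1\sqrt\nu=2A_2$, that is,
\[
\frac{4\sqrt\nu\,(1+5\nu)}{15\nu^2+10\nu-1}=2 .
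\]
The left side is $\sqrt5>2$ at $\nu=\frac15$ and $1$ at $\nu=1$, so again there is a solution. Since $V'(1)=1/(2A_2)$, the fibre over the first sphere has the leading metric
\[
\ed\xi^2+\tfrac14\xi^2\big((\ed\psi+\cos\vartheta_2\ed\phi_2)^2+g_2\big),
\]
which is that of $\R^4$. The bundle is the sum of two equal complex line bundles. Its second Stiefel--Whitney class vanishes, so it is trivial as a real bundle.
\end{proof}

\subsection{Geometry of background spacetime}

We write $x\geq0$ for a radial coordinate on the fibres of $X$, and call its positive level sets \emph{orbits}.

\begin{theorem}\label{thm model}
For some $\eps_0>0$, the manifold $\cL=\{t<(1+\eps_0)x\}\subset\R\times X$ carries an analytic vacuum metric
\[
g=-\ed t^2+\ed x^2+\gamma_{t,x},
\]
where $\gamma_{t,x}$ is a metric on the orbit, homogeneous of degree $2$ in $(t,x)$. It has the following properties.
\begin{enumerate}[label=\alph*.]
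\item The $t$-lines in $\{x=0,\ t<0\}$ are timelike geodesics. Along them $R_{\kappa\lambda\mu\nu}R^{\kappa\lambda\mu\nu}=Ct^{-4}$ with $C>0$.
\item Every orbit with $t\leq x$ has positive expansion along $\partial_t+\partial_x$.
\end{enumerate}
\end{theorem}

\begin{proof}
By \eqref{eqn einstein} the cone $-\ed T^2+T^2h$ is vacuum. Put $t=-T\cosh\xi$, $x=T\sinh\xi$ and $\zeta=\rho^2$. On $\{t<-x\}$ the cone metric becomes
\begin{equation}\label{eqn model}
g=-\ed t^2+\ed x^2+(t^2-x^2)\Big[\frac{(\zeta-1)(\zeta-\alpha\nu)}{\zeta-\nu}\,\sigma^2+\sum_iA_i(\zeta-\nu_i)g_i\Big].
\end{equation}
Here $\zeta$ is a function of $\varpi=\frac{t+x}{t-x}=e^{-2\xi}$, which we now continue. In terms of $w=1/\zeta$,
\[
\frac{\ed\varpi}{\varpi}=\Big(\frac{1-\nu w}{(1-w)(1-\alpha\nu w)}\Big)^{1/2}\frac{\ed w}{w}.
\]
Hence $\varpi=we^{J(w)}$ with $J$ analytic on $(-\infty,1)$, and $\ed\varpi/\ed w>0$. Thus $\zeta$ continues through the past cone $\varpi=0$ with a simple pole, and $(t^2-x^2)\zeta=(t-x)^2e^{J}$ is analytic and positive there.

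For $\varpi<0$ put $\zeta=-\varsigma^2$, with $\varsigma\to-\infty$ at the past cone. The equation becomes
\[
\ed\log|\varpi|=2\Big(\frac{\varsigma^2+\nu}{(\varsigma^2+1)(\varsigma^2+\alpha\nu)}\Big)^{1/2}\ed\varsigma .
\]
Since $\alpha\nu>0$, it defines an analytic diffeomorphism between $\varsigma\in\R$ and $\varpi\in(-\infty,0)$. So \eqref{eqn model} is analytic on $\{|t|<x\}$. Its orbit metric is positive there, because $\zeta\leq0$ and $t^2-x^2<0$.

Let $\varpi_*$ correspond to $\varsigma=0$. The coefficient in the last equation is even in $\varsigma$, so $\zeta(\varpi)=\zeta(\varpi_*^2/\varpi)$. Therefore $\zeta/\varpi$ is an analytic positive function of $1/\varpi$ near $1/\varpi=0$. As $(t^2-x^2)\zeta=(t+x)^2\zeta/\varpi$, the metric also extends analytically across the future cone $t=x>0$. It is vacuum by analytic continuation.

For a, the lines in question are the rays of the cone. The Kretschmann scalar of the cone is $T^{-4}|W|_h^2$, where $W$ is the Weyl tensor of $h$. The zero section of $X$ is the fixed set of a circle of isometries, so it is totally geodesic. It has positive curvature, whereas $W=0$ would force sectional curvature $-1$. Hence $W\neq0$ on it.

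For b, the lines $t-x=\mathrm{const}\leq0$ with fixed angles are null geodesics with affine parameter $t$. Along them the $(2\ell+1)$-th root of the volume of the orbit is concave, by the Raychaudhuri equation. It tends to infinity, by homogeneity and the regularity at $t=x$. So its derivative is everywhere positive.
\end{proof}

The function $t-x$ is nondecreasing along future directed causal curves. The cone $\{t=x\}$ is thus a Cauchy horizon issuing from the singular point, and it expands.

\section{Strategy to construct naked singularity}\label{sec 4}

The spacetime $\cL$ is asymptotically conical, and its orbits are not spheres. We must replace its end without hiding the singularity. There are four steps.
\begin{enumerate}[label=\alph*.]
\item In section \ref{sec 5} we attach a thin handle. We obtain an expanding \emph{sphere} $S_0$ which touches the Cauchy horizon. When moved a time $\eps$ to the past, it bounds smooth vacuum data $\Omega_\eps$.
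\item In section \ref{sec 6} we continue the outgoing null hypersurface of $S_0$ until a section is close, to high order, to a round sphere in Minkowski spacetime.
\item In section \ref{sec 7} we extend such a section to spatial and null infinity.
\item In section \ref{sec 8} we note that steps b and c control a layer inside the null hypersurface whose width does not depend on $\eps$. For small $\eps$ the Cauchy horizon enters this layer, and the singularity is seen from infinity.
\end{enumerate}

\section{Construction of initial leaf}\label{sec 5}

Take $\ell=1$ if $d=4,5$ and $\ell=2$ if $d\geq6$. We work in the product $\cL\times\R^{d-2\ell-2}$, with Euclidean coordinate $y$ on the second factor. If $d=4$ or $6$, read $y=0$.

\subsection{A surface touching the Cauchy horizon}

For a large constant $\Lambda$ define, on $X\times\R^{d-2\ell-2}$,
\[
z=|y|^2/\Lambda^2,\qquad f=x^2+z-1,\qquad \tau=1-2z .
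\]
The function $\ft=t-\tau$ has timelike gradient over $\{f<1\}$. The set $\{f\leq0\}$ is a $D^{d-2}$-bundle over $\Sp^2$, nontrivial for $\ell=1$ and trivial for $\ell=2$. Let $Y$ be its boundary. Since $\sqrt{1-z}\geq1-z$ for $0\leq z\leq1$,
\begin{equation}\label{eqn touch}
\tau\leq x\ \text{ on }\{f\geq0\},\quad\text{with equality only at }x=1,\ y=0 .
\end{equation}

On a spacelike hypersurface with second fundamental form $k$, the outgoing expansion of a level set of a function $\Psi$ is given by
\begin{equation}\label{eqn level}
|\nabla\Psi|\tr\chi=\tr_\perp\big(\Hess\Psi+|\nabla\Psi|\,k\big),
\end{equation}
where $\tr_\perp$ is the trace over the orthogonal complement of $\nabla\Psi$.

\begin{lemma}\label{lem Y}
For large $\Lambda$, the copy of $Y$ in $\{\ft=0\}$ has positive outgoing expansion.
\end{lemma}

\begin{proof}
As $\Lambda\to\infty$, the data near a point of $Y$ converge, uniformly in the point, to the product of a slice $\{t=\mathrm{const}\}$ of $\cL$ with Euclidean space. The function $f$ converges to $x^2+\mathrm{const}$.

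Where $x\leq x_0$, with $x_0$ small, $t$ is close to $-1$ and $|\nabla f|$ is small. There $\Hess f$ is close to a nonnegative form with the eigenvalue $2$ of multiplicity at least two, so \eqref{eqn level} is positive. Where $x\geq x_0$, the expansion converges to that of an orbit, which is positive by \eqref{eqn touch} and theorem \ref{thm model}.b.
\end{proof}

\subsection{Change of topology of the surface}

Fix such a $\Lambda$, and put $N_0=\{f<\frac14\}$.

\begin{proposition}\label{pro handle}
There are a $d$-manifold $N_1\supset N_0$, a compact domain $\Omega$ with $\{f\leq0\}\subset\Omega\subset N_1$, and a vacuum metric on an open set $\cU\subset\R_{\ft}\times N_1$ with $\ed\ft$ timelike, such that the following hold.
\begin{enumerate}[label=\alph*.]
\item Over $N_0$, $\cU$ coincides with $\cL\times\R^{d-2\ell-2}$. Moreover $\cU\supset\{0\}\times(\Omega\setminus\{f<0\})$.
\item $S=\partial\Omega$ is diffeomorphic to $\Sp^n$. If $d\geq6$, $\Omega$ is a ball. If $d=4,5$, $\Omega$ is the nontrivial $\Sp^{d-2}$-bundle over $\Sp^2$ with a ball removed.
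\item $S$ coincides with $Y$ near some point with $x=1$, $y=0$.
\item $S_0=\{0\}\times S$ has positive outgoing expansion.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The handle.} If $d\geq6$, attach a $3$-handle to $\Sp^2\times D^{d-2}$ along $\Sp^2\times\{\mathrm{pt}\}$ with the product framing. The result is a ball. If $d=4,5$, attach a $(d-2)$-handle along a fibre of $Y\to\Sp^2$, framed by a disc in the base. The result is the double of the disc bundle with $D^2\times D^{d-2}$ removed. In both cases the index $j$ satisfies $j\leq d-2$, and the attaching sphere misses some point with $x=1$, $y=0$.

\emph{A vacuum metric near the handle.} Identify $\{\ft=0,\ 0\leq f<1\}$ with $Y\times[0,1)$ by the gradient flow of $f$. Let $\Sp^{j-1}\times D^{d-j}\subset Y$ be the attaching region. The spacelike submanifold
\[
\Sp^{j-1}\times(\tfrac14,1)\times D^{d-j-1}
\]
has codimension two. Cap it off abstractly at $f=1$ with $D^j\times D^{d-j-1}$, and regard the result as part of a closed manifold.

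The characteristic data in \ref{subsec basic}.b are free. So we can keep those of the model near the core for $\frac13\leq f\leq\frac34$, and extend them to this closed manifold. We obtain a vacuum metric on a small future wedge, isometric to the model near the part $\frac12\leq f\leq\frac23$ of the core.

Push the core a small distance along a future timelike normal, by an amount which vanishes for $f\leq\frac13$ and is a positive constant for $f\geq\frac12$ and on the cap. This gives a spacelike $j$-disc $C$. It lies in the model for $f<\frac23$, and in the open wedge for $f>\frac12$. Glue thin neighbourhoods of these two parts of $C$ to each other and to the model over $N_0$. Thicken $C$, using the framing of the handle, to a spacelike hypersurface continuing $\{\ft=0\}$. Flowing it by a timelike extension of $\partial_t$ defines $N_1$, $\cU$ and $\ft$.

\emph{The boundary.} Work in $\{\ft=0\}$, and prolong $C$ slightly into $\{f<0\}$. Extend $f$ from $N_0$ to $N_1$, positive outside $\{f\leq0\}$ and with $\nabla f$ tangent to $C$ along $C$. Let $\varrho$ be the distance to $C$. Then
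\[
\Hess\varrho=\varrho^{-1}\Pi+O(1),\qquad \Pi\nabla f=O(\varrho),\qquad \nabla f\cdot\nabla\varrho=O(\varrho),
\]
where $\Pi$ is an orthogonal projection of rank $d-j-1\geq1$ with $\Pi\nabla\varrho=0$.

For a large $A$ and a small $\varrho_1<1/A$, choose a nondecreasing function $G$ with $G'=e^{A\varrho}/\varrho$ on $(0,\varrho_1]$ and $G=0$ on $[2\varrho_1,\infty)$. For small $\mu>0$ put
\[
\Psi=f+\mu G(\varrho),\qquad \Omega=\{\Psi\leq0\},
\]
with $\Psi=-\infty$ on $C$. Then $\Omega$ is the union of $\{f\leq0\}$ and a tube around $C$ whose radius decreases with $f$. We check that $\nabla\Psi\neq0$ and that \eqref{eqn level} is positive on $\{\Psi=0\}$. Where $\varrho\geq\varrho_1$, this follows from lemma \ref{lem Y} as $\mu\to0$.

Where $\varrho\leq\varrho_1$, put $m=\mu G'$. Fix a small $m_0>0$, independently of $A$. If $m\leq m_0$, then $\varrho\geq\mu/m_0$, so $f=O(\mu|\log\mu|)$ and the point is close to $Y$. Also $\nabla\Psi$ is within $m_0$ of $\nabla f$. Hence $\tr_\perp(\Hess f+|\nabla\Psi|k)>0$ by lemma \ref{lem Y}. If $m\geq m_0$, then $|\nabla\Psi|\geq m/2$, and the same trace is at least $-C_1(1+m)$.

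In both cases $|\nabla\Psi|$ is bounded below. Since $G''=(A-\varrho^{-1})G'\leq0$, we obtain
\[
\tr_\perp\Hess(\mu G)\geq m\big(A-\varrho^{-1}\big)+m\big(\varrho^{-1}-C_1\big)=(A-C_1)m .
\]
The constant $C_1$ does not depend on $A$. It remains to choose $A$ with $(A-2C_1)m_0>C_1$, then $\varrho_1$, then $\mu$.
\end{proof}

\subsection{Perturbation of initial leaf}

Let $\cB\subset\cU$ be the set $\{t\geq x\}$ over $N_0$. By \eqref{eqn touch} we may take $\cU$ so thin over $N_1\setminus N_0$ that $\cB$ is closed. Put $S_\eps=\{-\eps\}\times S$, which misses $\cB$ for $\eps>0$. Near $S_\eps$ use the coordinates \eqref{eqn normal} of its outgoing null hypersurface, with $v=0$ and $L\ft=1$ on $S_\eps$. Let $\cC_\eps=\{v=0,\ s\leq0\}$.

\begin{lemma}\label{lem slice}
There is $\ft_1>0$ such that the following holds for all small $\eps>0$. The sphere $S_\eps$ bounds a smooth, spacelike, acausal graph $\Omega_\eps\subset\cU\setminus\cB$ over $\Omega$, which equals $\{\ft=-\eps\}$ near $S_\eps$. Its future domain of dependence $D^+(\Omega_\eps)$ in $\cU\setminus\cB$ contains each point of $\cC_\eps\setminus\cB$ with $\ft<\ft_1$, and all nearby points with $v\leq0$ and $\ft\geq-\eps$.
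\end{lemma}

\begin{proof}
Over $N_0$ consider the graph
\[
t=\min\big\{\tau-\eps,\ (1-\tfrac\eps4)x-\tfrac\eps4\big\}.
\]
It lies in $\{t<x\}$, and both entries have gradient less than $1$ in $(x,y)$. On $\{f\geq0\}$ the first entry is smaller than the second by at least $\eps/2$, because $\tau\leq\min\{x,1\}$. Replace $x$ by $\sqrt{x^2+\mu^2}$ with $\mu\ll\eps$, and regularise the minimum from below. This gives a smooth spacelike graph $\ft=\varphi\leq-\eps$ in $\{t<x\}$, with $\varphi=-\eps$ outside a compact subset of $\{f<0\}$. It is acausal since $\ft-\varphi$ has timelike gradient.

Follow a past inextendible causal curve from one of the points described. If $\ft_1$ is small, the curve stays in the coordinate neighbourhood of $S_\eps$ until $\ft=-\eps$. As $v$ does not increase, it reaches this level over $\Omega$. If it is not yet on $\Omega_\eps$, it enters the region $\{\varphi<\ft\leq-\eps\}$ over $\{f<0\}$. There $t-x$ is negative and does not increase. So the curve is confined to a compact subset of the model until it meets $\Omega_\eps$, and it must meet it.
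\end{proof}

\section{Construction of null hypersurface from initial leaf}\label{sec 6}

We show that the outgoing null hypersurface of any expanding sphere can be continued so as to become almost flat. The transversal derivatives $\gamma_j$ are not estimated. They are made small by a boost at a section which is almost marginally trapped.

\begin{proposition}\label{pro null}
Let $S_0$ be a spacelike $n$-sphere with $\tr\chi>0$ in a vacuum spacetime, where $n\geq3$. Let $K\in\mathbb N$ and $\delta>0$. For some $c>0$, the Taylor series of the metric along $\{|v|\leq2c\}$ extends to a formal vacuum solution along $\cH=[-2c,\infty)\times S_0$ with the following property.

There are a section $S_*\subset\{v>2c\}$ and coordinates $(\bt,\bx)$ near it, with $r=|\bx|$, in which
\[
\cH=\{\bt=r-1\},\qquad S_*=\{\bt=0,\ r=1\},
\]
and in which a constant multiple of the metric differs from the Minkowski metric by less than $\delta$ on $S_*$, together with all derivatives of order at most $K$.
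\end{proposition}

\begin{proof}
By \ref{subsec basic}.a we have only to choose $\tg$. Let $\cg$ be the unit round metric.

\emph{Step a. Making the foliation round.} Continue $\tg$ over $[2c,3c]$ so that it becomes constant in $v$, with $\partial_v\tg$ bounded independently of $c$. For small $c$ we still have $\tr\chi>0$. So $v\,\partial_v\Phi/\Phi>a_0$ at $v=3c$ for some $a_0\in(0,1)$.

Choose a path of metrics with fixed volume form from $\tg(3c)$ to the conformal class of $\cg$, constant near its ends. Traverse it with parameter $\mu\log(v/3c)$. For small $\mu$, the coefficient in \eqref{eqn ray} satisfies $\frac1{4n}|\partial_v\tg|^2\leq a_0(1-a_0)v^{-2}$. Comparison with $v^{a_0}$ gives $\partial_v\Phi/\Phi\geq a_0/v>0$.

After the path ends we have $\gamma=r^2\cg$, where $r$ is an increasing affine function of $v$ on each generator. Take $r$ as the new affine parameter. In the new foliation the right side of \eqref{eqn eta} vanishes, so $r^n\eta$ is independent of $r$. Go out to a large radius $R_0$ and rescale the metric by $R_0^{-2}$, which leaves the $1$-form $\eta$ unchanged. Renaming the parameter, we have near $v=1$
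\[
\gamma=v^2\cg,\qquad \eta=O(R_0^{-n})\ \text{ in every }C^k .
\]

\emph{Step b. Reducing the expansion.} The trace-free symmetric endomorphisms of $T\Sp^n$ form a bundle of rank $\frac12n(n+1)-1>n$. It therefore has a smooth section $E$ with $|E|^2=4n$. Fix a nonzero $\psi\in C_c^\infty(1,2)$, and on $[1,2]$ put
\[
\tg=\cg\,e^{\phi E},\qquad \phi(v)=a\lambda^{-1}\psi(v)\sin\lambda v .
\]
Equation \eqref{eqn ray} becomes $\Phi''=-(\phi')^2\Phi$ with $\Phi(1)=\Phi'(1)=1$. So $\Phi$ depends on $v$ only.

Increase $a$ from $0$. As long as $\Phi'(2)>0$, we have $0<\Phi'\leq1$ and $1\leq\Phi\leq2$, hence $\int(\phi')^2\ed v<1$. So there is a first value $a_*$ at which $\Phi'(2)=0$, and $a_*$ is bounded as $\lambda\to\infty$.

For an endomorphism $E$ symmetric with respect to $\tg$,
\[
(\dv_{\tg}E)_i=(\det\tg)^{-1/2}\partial_j\big((\det\tg)^{1/2}E^j_i\big)-\tfrac12\tr(E\tg^{-1}\partial_i\tg).
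\]
Here $\det\tg=\det\cg$, and the last trace differs from that for $\cg$ by $\phi\tr(E\partial_iE)=0$. Therefore \eqref{eqn eta} reads
\[
\partial_v(\Phi^n\eta)=\tfrac12\Phi^n\phi'\dv_{\cg}E .
\]
Integration by parts gives $\int\Phi^n\phi'\,\ed v=O(\lambda^{-1})$. Thus at $v=2$ the metric is exactly round and $\eta=O(R_0^{-n}+\lambda^{-1})$ in every $C^k$, uniformly for $a\leq a_*$.

\emph{Step c. The red-shift.} Fix $R_0$ and $\lambda$, and let $a\uparrow a_*$. Each $\gamma_j$ at $v=2$ stays bounded, since the formal solution is continuous in $a$ up to $a_*$. The expansion is a positive constant tending to $0$. Rescale the metric by $\Phi(2)^{-2}\in[\frac14,1]$, and apply the boost \eqref{eqn boost} with $\beta=\tr\chi/n\to0$. The state becomes
\[
(\cg,\ n,\ \eta,\ \beta\gamma_1,\ \beta^2\gamma_2,\ \dots).
\]
By choosing first $R_0,\lambda$ and then $a<a_*$, we can place it in any given neighbourhood of $(\cg,n,0,0,\dots)$.

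This last state is that of the section $r=1$ of $\{U=0\}$, with $L=\partial_r$, in the Schwarzschild metric
\[
-(1-r^{1-n})\,\ed U^2-2\,\ed U\,\ed r+r^2\cg .
\]
Indeed the transversal null hypersurface of that section is the horizon $r=1$, along which $\gamma$ is constant.

Continue our null hypersurface with $\gamma=r^2\cg$ for all $r\geq1$. Choose $R$ at the outset so large that the Schwarzschild metric, rescaled by $R^{-2}$, is within $\delta/2$ of the Minkowski metric at $r=R$ to order $K$. By \ref{subsec basic}.a, if the neighbourhood above is small enough, our formal solution is within $\delta/2$ of the Schwarzschild one there. Take $S_*=\{r=R\}$.
\end{proof}

\section{Asymptotic geometry at spatial and null infinity}\label{sec 7}

In this section we extend almost flat data from a thin shell. The smallness required does not depend on the thickness of the shell.

\begin{proposition}\label{pro far}
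Let $\frac{d-1}2<p<d-2$. There are $K$ and $\delta>0$ with the following property. Let $(\bar g,k)$ be smooth vacuum data on $\{r_1\leq r\leq r_2\}\subset\R^d$, where $\frac78\leq r_1<1<r_2\leq\frac98$. Suppose that $(\bar g-e,k)$ and its derivatives up to order $K$ are bounded by $\delta$. Then the following hold.
\begin{enumerate}[label=\alph*.]
\item The data extend to smooth vacuum data on $\{r\geq r_1\}$, asymptotically flat of order $p$.
\item The extension has a future development in $[0,\infty)\times\R^d$ bounded by the outgoing null hypersurface of $\{r=r_1\}$. The outgoing null hypersurfaces of the spheres $\{r=1-u\}$, $|u|\leq1-r_1$, are the level sets of a smooth optical function $u$, and they reach null infinity.
\item There is an affine parameter $v$ on $\{u=0\}$ with the following property. For every $u_0\in(0,1-r_1)$, every generator of $\{u=u_0\}$ and every large $v$, one of the geodesics in definition \ref{def incomplete} issuing from the section $v$ meets that generator, after affine length at most $2u_0$.
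\end{enumerate}
\end{proposition}

\begin{proof}
\emph{a.} Extend the pair smoothly across both boundary spheres, so that it is flat for $r\geq2$. Using Taylor polynomials and Borel's lemma, we can do this with $C^{K'}$ norm $O(\delta)$, where $K'$ is as large as we wish if $K$ is large. The extension need not satisfy the constraints. We correct it on $\{r\geq r_2\}$, where its error is smooth and vanishes to infinite order at $r=r_2$.

We use the conic operators of \cite{MT2022}. After an invertible change of the traces, the constraint operator linearised at $(e,0)$ is $(H,\pi)\mapsto(\partial_i\partial_jH^{ij},\partial_i\pi^{ij})$. For $\kappa\in C^\infty(\Sp^n)$ with integral $1$, put
\[
\mathcal K^i=\kappa(\bx/r)\,\bx^i r^{-d},\qquad \mathcal K^{ij}=\bx^j\mathcal K^i .
\]
Then $\partial_i\mathcal K^i$ is the Dirac mass and $\partial_i\mathcal K^{ij}=\mathcal K^j$. Hence a right inverse is
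\[
(F^0,F^j)\mapsto\big(\mathcal K^{ij}*F^0,\ \ \mathcal K^i*F^j+\mathcal K^j*F^i-\partial_l\mathcal K^{ij}*F^l\big).
\]
Split the source by a partition of unity into sectors of angular radius $\pi/4$, cut off near the origin. For each piece use a $\kappa$ supported in the same sector. The resulting right inverse $\mathcal S$ preserves the property of being supported in $\{r\geq r_2\}$.

The kernels are smooth away from $0$ and homogeneous of degrees $2-d$ and $1-d$. As for the Newtonian potential, $\mathcal S$ is therefore bounded between the weighted H\"older spaces
\[
C^{m,1/2}_{-p-2}\longrightarrow C^{m+2,1/2}_{-p}\times C^{m+1,1/2}_{-p-1},
\]
since $0<p<d-2$. The nonlinear terms have the forms $\mathbf h\,\partial^2\mathbf h$, $(\partial\mathbf h)^2$, $k^2$, $\mathbf h\,\partial k$ and $k\,\partial\mathbf h$, where $\mathbf h=\bar g-e$. For $m=K'-3$ the contraction principle gives a correction of size $O(\delta)$, supported in $\{r\geq r_2\}$, which removes the error there.

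To obtain smoothness and the decay of all derivatives, take difference quotients of the fixed point equation along $\partial_i$ and $\bx^i\partial_j$. The commutators of these fields with $\mathcal S$ have the same mapping properties. At each order the top derivative solves the same linear equation, whose operator is a small perturbation of the identity. Induction gives the claim.

\emph{b.} We now have a small pair on all of $\R^d$ which is vacuum for $r\geq r_1$. Evolve it by the reduced Einstein equations in harmonic gauge. By lemma \ref{lem global} the solution is global. It is vacuum in the domain of dependence of $\{r>r_1\}$. On $\{\frac12\leq r-\bt\leq\frac32\}$ it differs from the Minkowski metric by $O(\delta(1+\bt)^{-3/2})$, and so do its derivatives of order at most three along translations and rotations.

Use the coordinates $q=r-\bt$ and $\omega\in\Sp^n$, with conjugate momenta $P$ and $\Theta$. Outgoing null geodesics parameterised by $\bt$ are the orbits of the Hamiltonian
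\[
\sqrt{P^2+(\bt+q)^{-2}|\Theta|^2}-P+\mathcal E .
\]
Near $P=1$, $\Theta=0$, the explicit part is $O((1+\bt)^{-2})$ and $\mathcal E$ is $O(\delta(1+\bt)^{-3/2})$, both in $C^2$ with respect to $(q,\omega,P,\Theta)$. These bounds are integrable in $\bt$. By Gronwall's inequality the flow is $O(\delta)$-close in $C^1$, uniformly in $\bt$, to the flow with $\mathcal E=0$. The latter fixes every point with $\Theta=0$.

So the map which sends $(q,\omega)$ at $\bt=0$, with $P=1$ and $\Theta=0$, to its position at time $\bt$ is $O(\delta)$-close to the identity in $C^1$. The eikonal equation with $u=1-r$ at $\bt=0$ thus has a smooth solution for all $\bt\geq0$, with
\[
u=\bt-r+1+O(\delta),\qquad \ed u=\ed\bt-\ed r+O(\delta).
\]
The generators $L=-\nabla u$ satisfy $L\bt=1+O(\delta)$, so they are complete. This proves b.

\emph{c.} Define $v$ by $Lv=1$, with $v=0$ at $\bt=0$. The $C^1$ bound shows that the angular derivatives of $v$ at fixed $\bt$ are $O(\delta\bt)$. Thus the tangent planes of the sections are $O(\delta)$-close to those of coordinate spheres, and $N=\frac12(\partial_\bt-\partial_r)+O(\delta)$.

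For large $v$, the derivative of $u$ along the geodesics with velocity $N$ stays above $\frac12$. They therefore cross every level $u\leq u_0$ transversally, within affine length $2u_0$. This defines a continuous map from the section to the sphere of generators of $\{u=u_0\}$. The intermediate levels give a homotopy from this map to the identity, so it is onto.
\end{proof}

\section{Naked singularity from smooth initial data}\label{sec 8}

We can now state and prove the main theorem.

\begin{theorem}\label{thm main}
Let $d\geq4$ and $\frac{d-1}2<p<d-2$. There are smooth vacuum initial data $(\Sigma,\bar g,k)$ of dimension $d$, asymptotically flat of order $p$ with one end, whose maximal future globally hyperbolic development $(M,g)$ has the following properties.
\begin{enumerate}[label=\alph*.]
\item $M$ contains a timelike geodesic $\Gamma:[t_0,0)\to M$, parameterised by proper time, every point of which is visible. Along it $R_{\kappa\lambda\mu\nu}R^{\kappa\lambda\mu\nu}=Ct^{-4}$ with $C>0$.
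\item Future null infinity of $M$ is incomplete.
\end{enumerate}
If $d\geq6$, then $\Sigma$ is diffeomorphic to $\R^d$. If $d=4,5$, then $\Sigma$ is the nontrivial $\Sp^{d-2}$-bundle over $\Sp^2$ with a point removed.
\end{theorem}

\begin{proof}
\emph{Step 1. A layer of uniform width.} Take $K$ and $\delta$ from proposition \ref{pro far}. Apply proposition \ref{pro null} to the sphere $S_0$ of proposition \ref{pro handle}, with such accuracy that the data induced on $\{\bt=0\}$ are within $\delta/2$ of the flat data at $S_*$, to order $K$. Call the formal solution $\fg_0$. The constant factor in proposition \ref{pro null} affects none of the conclusions, and we suppress it.

The metric of $\cU$, written in the coordinates \eqref{eqn normal} of $S_\eps$, depends smoothly on $\eps$. Continue its conformal class beyond $v=2c$ so that it converges to that of $\fg_0$. By \ref{subsec basic}.a we obtain formal solutions $\fg_\eps\to\fg_0$ on a compact part of $\cH$ extending beyond $S_*$. Let $\cV$ and $g_\eps$ be given by lemma \ref{lem real}.

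Since $g_\eps\to g_0$ on $\cV$, there is $r_1\in[\frac78,1)$ such that the following hold for all small $\eps$.
\begin{enumerate}[label=\roman*.]
\item The data of $g_\eps$ on $\{\bt=0,\ r_1\leq r\leq1\}$ are within $3\delta/4$ of the flat data to order $K$.
\item The outgoing null hypersurfaces of the spheres $\{\bt=0,\ r=1-u\}$, for $0\leq u\leq u_1:=1-r_1$, extend to the past inside $\cV$ as far as $v=-c/2$. They are the level sets of a smooth optical function $u$, comparable to $-s$ uniformly in $\eps$.
\item On $\cC_\eps\cap\{u\leq u_1\}$ we have $\ft<\ft_1$, with $\ft_1$ as in lemma \ref{lem slice}.
\end{enumerate}
For ii we use that $\cH=\{u=0\}$ has no focal points, and that the inner product of its generator with the variation field of the family is constant along $\cH$.

\emph{Step 2. The Cauchy horizon enters the layer.} By proposition \ref{pro handle}.c, $S_\eps$ contains a point with $(t,x,y)=(1-\eps,1,0)$ at which the incoming null normal is $\partial_t-\partial_x$. The corresponding generator of $\cC_\eps$ meets $\cB$ after time $\eps/2$. Hence
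\[
u_0=\min\{u:\ \cC_\eps\cap\cB\}
\]
satisfies $0<u_0=O(\eps)$. Fix a small $\eps$ with $u_0<u_1$, and let $q$ be a point where the minimum is attained. Then $t=x$ at $q$. By \eqref{eqn touch}, $x(q)$ is close to $1$ and $y(q)$ is close to $0$.

\emph{Step 3. The initial data.} Choose $r_2>1$ so close to $1$ that proposition \ref{pro far} applies to the data of $g_\eps$ on $\{r_1\leq r\leq r_2\}$. This gives an asymptotically flat end and its development.

Prolong $\Omega_\eps$ slightly into $\{s>0\}$ as a spacelike hypersurface for $g_\eps$. For small $\kappa$, the hypersurface $\{s=\kappa(1+v)\}$ is spacelike. It meets both this prolongation and $\{\bt=0,\ 1<r<r_2\}$ transversally in spheres. Let $\Sigma$ consist of the prolonged $\Omega_\eps$, the annulus between the two spheres, and the end outside the second sphere. Round off the two corners inside $\{s>0\}$. This is possible because being spacelike is a convex condition on the gradient of a graph.

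The induced data are smooth, vacuum and asymptotically flat of order $p$. The manifold $\Sigma$ is diffeomorphic to the interior of $\Omega$.

\emph{Step 4. A development.} Consider the following three regions.
\begin{enumerate}[label=$\cD_{\arabic*}$:]
\item the union of $\Omega_\eps$ and the interior of $D^+(\Omega_\eps)$ in $\cU\setminus\cB$;
\item the region, with metric $g_\eps$, bounded by $\Sigma$, $\{v=0\}$, $\{u=u_0\}$ and $\{\bt=0\}$, with $\{u=u_0\}$ excluded;
\item the part of the development in proposition \ref{pro far} strictly outside $\{u=u_0\}$.
\end{enumerate}
At the rounded outer corner we keep the future of $\Sigma$.

By the choice of $u_0$, the set $\cC_\eps\cap\{u<u_0\}$ misses $\cB$. By lemma \ref{lem slice} we can glue $\cD_1$ to $\cD_2$ along it. The metric is smooth there, since $g_\eps$ is the metric of $\cU$ on $\cV\cap\{v\leq c\}$. The regions $\cD_2$ and $\cD_3$ glue smoothly along their common Cauchy data on $\{\bt=0\}$, and their optical functions agree.

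Let $\cD$ be the union. A past inextendible causal curve in $\cD_3$ reaches $\Sigma$ or $\cD_2$. In $\cD_2$ it cannot increase $u$ or return to the future side of $\cH$, so it stays in a compact set until it reaches $\Sigma$ or $\cC_\eps\cap\{u<u_0\}$. From the latter set, and from $\cD_1$, it reaches $\Omega_\eps$. Thus $\cD$ is a globally hyperbolic future development of $\Sigma$, and it embeds isometrically in $M$.

\emph{Step 5. Visibility and incompleteness.} Let $\Gamma$ be the $t$-line in $\{x=0\}$ with the same $y$ and the same base point in $\Sp^2$ as $q$, starting on $\Omega_\eps$. Theorem \ref{thm model}.a gives the curvature along it. For each $t<0$, the straight segment in the $(t,x)$-plane from $\Gamma(t)$ to $q$ is timelike.

Consider the generator of $\{u=u_0\}$ through $q$. By proposition \ref{pro far}.c, for every large $v$ one of the geodesics $\Upsilon$ of definition \ref{def incomplete} starts from the section $v$ of $\{u=0\}$ and meets this generator, at a point $\Upsilon(\lambda_0)$ with $\lambda_0\leq2u_0$. We have $\Upsilon([0,\lambda_0))\subset\cD$. We claim that
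\begin{equation}\label{eqn claim}
\Gamma\subset I^-\big(\Upsilon([0,\lambda_0))\big)\quad\text{in }\cD .
\end{equation}

Fix $t$, and take a point $q'\in\cV$ just before $q$ on the segment from $\Gamma(t)$. In the smooth layer $\{0<u<u_1\}$, the point $\Upsilon(\lambda_0)$ is in the causal future of $q$, hence in the timelike future of $q'$. So is $\Upsilon(\lambda)$ for some $\lambda<\lambda_0$. A timelike curve from $q'$ to $\Upsilon(\lambda)$ has $u<u_0$ throughout. It therefore crosses $\{v=0\}$ at a point of $\cC_\eps\cap\{u<u_0\}$, and lies in $\cD_2\cup\cD_3$ afterwards.

The part from $\Gamma(t)$ up to the crossing point avoids $\cB$, since $t-x$ increases along it. It lies to the future of $\Omega_\eps$ and in the timelike past of a point of $D^+(\Omega_\eps)$. So it lies in $\cD_1$. This proves \eqref{eqn claim}.

The point $\Upsilon(\lambda)$ lies on a level set of $u$ which reaches null infinity within $\cD$. So every point of $\Gamma$ is visible, which proves a.

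Suppose that $\Upsilon$ extended in $M$ to the parameter $\lambda_0$, with endpoint $q_\infty$. By \eqref{eqn claim}, $\Gamma$ would lie in the compact set $J^-(q_\infty)\cap J^+(\Sigma)$. This is impossible, as the Kretschmann scalar is unbounded on $\Gamma$. Hence the maximal geodesic $\Upsilon$ has affine length at most $2u_0$ in $M$, for every large $v$. This proves b.
\end{proof}

\section{Outlook on four dimensions and stability}\label{sec 9}

The main obstacle to the method in $3+1$ dimensions is the local model. Three dimensional Einstein metrics have constant curvature, so the cones of section \ref{sec 3} would be flat. A smooth model in that dimension has to come from a different mechanism, such as the twisted self-similarity of \cite{RS2023} or discrete self-similarity.

In dimensions $d=4,5$, the topology of $\Sigma$ is dictated by the model, which is not spin. We do not know whether theorem \ref{thm main} holds on $\R^4$ or $\R^5$.

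Finally, it is natural to expect that the solutions of theorem \ref{thm model} lie on the threshold between re-expansion of the $2$-sphere and the formation of a black hole. We have not proved this. Since the metrics are explicit, their linearised perturbations in the symmetric class reduce to ordinary differential equations, which would be the first thing to examine.

\appendix

\section{Derivation of equation \eqref{eqn einstein}}\label{appen A}

Put $X_i=\rho^2-\nu_i$, $a_i=\sqrt{A_iX_i}$ and $P=\prod_iX_i$, and let a prime denote $\ed/\ed\rho$. The form $\ed\sigma$ is parallel on the base, so the Ricci tensor of \eqref{eqn h} is diagonal. By the standard formulae for a family of circle bundle metrics, its eigenvalues on the $i$-th sphere, on the circle and in the radial direction satisfy
\begin{align*}
\Ric_i&=-\frac1P\Big(\frac{PV\rho}{X_i}\Big)'+\frac1{A_iX_i}-\frac{2\nu_iV}{X_i^2},\\
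\Ric_\sigma&=-\frac{(PV')'}{2P}+\sum_i\frac{2\nu_iV}{X_i^2},\\
\Ric_\rho-\Ric_\sigma&=-2V\sum_i\Big(\frac{a_i''}{a_i}+\frac{\nu_i}{X_i^2}\Big).
\end{align*}
\begin{enumerate}[label=\alph*.]
\item The last expression vanishes, since $a_i''/a_i=-\nu_i/X_i^2$.
\item Put $G=PV/\rho=(\rho^2-1)^\ell(\rho^2-\alpha\nu)/\rho$. Expanding for $\ell=1,2$ and using the definition of $\alpha$, we find
\[
G'=P\,(2\ell+1+\alpha\rho^{-2}).
\]
\item We have $(G\rho^2/X_i)'=G'\rho^2/X_i-2\nu_iPV/X_i^2$. Hence
\[
\Ric_i=\frac{A_i^{-1}-(2\ell+1)\rho^2-\alpha}{X_i}=-(2\ell+1).
\]
\item We have $PV'=G+\rho G'-G\sum_i2\rho^2/X_i$. Differentiating and using b gives
\[
(PV')'=2(2\ell+1)P+PV\sum_i\frac{4\nu_i}{X_i^2},
\]
so $\Ric_\sigma=-(2\ell+1)$.
\end{enumerate}

\section{Global existence for the reduced equations}\label{appen B}

In harmonic gauge, the difference $\mathbf h$ between $g$ and the Minkowski metric satisfies
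\begin{equation}\label{eqn reduced}
g^{\mu\nu}\partial_\mu\partial_\nu\mathbf h=Q(\mathbf h)(\partial\mathbf h,\partial\mathbf h).
\end{equation}
The next lemma is the simple higher dimensional case of the method of \cite{LR2010}; compare \cite{CCL2006}. We give the argument because we apply it to data which satisfy the constraints only for $r\geq r_1$. Let $Z$ denote the translations, rotations, boosts and scaling. Put $q=r-\bt$ and $\langle q\rangle=1+|q|$.

\begin{lemma}\label{lem global}
Let $d\geq4$ and $p>\frac{d-1}2$. Suppose that smooth data for \eqref{eqn reduced} satisfy $|\partial^j\mathbf h|\leq\delta\langle r\rangle^{-p-j}$ at $\bt=0$, for all $j$ up to a sufficiently large order. If $\delta$ is small, the solution is smooth and global, and
\begin{equation}\label{eqn decay}
|Z^I\mathbf h|\leq C\delta\,(1+\bt+r)^{-(d-1)/2}\langle q\rangle^{1/2},\qquad |I|\leq3 .
\end{equation}
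\end{lemma}

\begin{proof}
Fix $0<\mu<p-\frac{d-1}2$. Put $w=1$ for $q\leq0$ and $w=\langle q\rangle^{1+2\mu}$ for $q\geq0$. For a large integer $m$ define
\[
\mathcal E(\bt)=\sum_{|I|\leq m}\int w\,|\partial Z^I\mathbf h|^2\,\ed\bx .
\]
Then $\mathcal E(0)\leq C_0\delta^2$. Assume that $\mathcal E\leq2C_0\delta^2$ on some time interval.

For $|I|\leq\frac m2+3$, the weighted Klainerman--Sobolev inequality gives
\[
|\partial Z^I\mathbf h|\leq C\delta\,(1+\bt+r)^{-(d-1)/2}\langle q\rangle^{-1/2}w^{-1/2}.
\]
Integrating from $\bt=0$ along the lines $\bt+r=\mathrm{const}$ gives \eqref{eqn decay} for the same $I$. In particular
\begin{equation}\label{eqn low}
|\partial Z^I\mathbf h|+\langle q\rangle^{-1}|Z^I\mathbf h|\leq C\delta(1+\bt)^{-3/2}.
\end{equation}
The function $w/\langle q\rangle$ is increasing in $r$, with derivative comparable to $w/\langle q\rangle^2$. Integration by parts therefore yields the Hardy inequality
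\[
\int w\langle q\rangle^{-2}|Z^I\mathbf h|^2\,\ed\bx\leq C\mathcal E,\qquad |I|\leq m .
\]

Commute \eqref{eqn reduced} with $Z^I$, $|I|\leq m$. Up to bounded factors, the source consists of terms $\partial Z^J\mathbf h\,\partial Z^{J'}\mathbf h$, terms $Z^J\mathbf h\,\partial^2Z^{J'}\mathbf h$ with $|J'|<|I|$, and cubic terms with better decay. Here $|J|+|J'|\leq|I|$. In the second kind we use $|\partial^2\phi|\leq C\langle q\rangle^{-1}\sum_{|J|\leq1}|\partial Z^J\phi|$.

In each product, one factor obeys \eqref{eqn low} and the other is controlled by $\mathcal E$ or by the Hardy inequality. In the energy identity with multiplier $w\,\partial_\bt$, the Minkowskian term containing $w'$ has the favourable sign. The remaining terms are bounded by $C(|\partial\mathbf h|+\langle q\rangle^{-1}|\mathbf h|)$ times the energy density. Hence
\[
\mathcal E(\bt)\leq(1+C\delta)\mathcal E(0)+C\delta\int_0^{\bt}(1+\bt')^{-3/2}\mathcal E(\bt')\,\ed\bt' .
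\]
For small $\delta$ this improves the assumption, and the lemma follows by continuity and persistence of regularity.
\end{proof}

\end{document}
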